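\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator*{\argmin}{argmin}

\title{A Randomized Block Primal-Dual Algorithm with First-Order Iteration Cost\\ and Rates Independent of the Number of Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimization of a separable convex function with $n$ bounded blocks under $d$ linear constraints. After normalization, the best known randomized block primal-dual methods need $\Ot(n+\sqrt n/\eps)$ block updates to reach accuracy $\eps$. They are designed for $d\ll n$, but their bounds do not improve in that case. We give an algorithm that needs $\Ot(n+\sqrt d/\eps)$ updates, and $\Ot(n+\sqrt{d/(\mu\eps)})$ updates if the dual problem is $\mu$-strongly convex. The blocks are arbitrary black boxes. An update costs one block oracle call and time linear in the number of nonzero entries of the matrix block. The primal output is a single proximal point, with no averaging. On the dual side, the method minimizes any Lipschitz convex finite sum on $\R^d$ with $\Ot(n+\sqrt d/\eps)$ subgradient calls, $\Oc(d)$ operations per call, and $\Oc(d)$ memory. A lower bound shows that, up to logarithmic factors, no algorithm reaches an accuracy better than our $\sqrt d/n$ with nearly linear work.
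\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the separable convex program
\begin{equation}\label{P}\tag{P}
f^\star:=\min_{x\in\R^p}\Big\{f(x):=\sum_{i=1}^n f_i(x_i)\quad\text{s.t.}\quad Kx:=\sum_{i=1}^nK_ix_i=b\Big\}.
\end{equation}
Each $f_i:\R^{p_i}\to\R\cup\{+\infty\}$ is proper, closed, and convex with bounded domain, $K_i\in\R^{d\times p_i}$, and $b\in\R^d$. For $\mu>0$ we also treat the penalized problem
\begin{equation}\label{Pmu}\tag{P$_\mu$}
F_\mu^\star:=\min_{x\in\R^p}\Big\{F_\mu(x):=f(x)+\frac1{2\mu}\norm{Kx-b}^2\Big\}.
\end{equation}
Written as minimization problems, the duals of \eqref{P} and \eqref{Pmu} are the cases $\mu=0$ and $\mu>0$ of
\begin{equation}\label{D}\tag{D}
\Psi_\mu^\star:=\min_{y\in\R^d}\Big\{\Psi_\mu(y):=\sum_{i=1}^n\phi_i(y)+\ip{b,y}+\frac\mu2\norm y^2\Big\},\qquad \phi_i(y):=f_i^*(-K_i^\top y).
\end{equation}
Every finite sum of Lipschitz convex functions on $\R^d$ has this form.

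\medskip\noindent\textbf{Motivation.}
Tran-Dinh and Liu \cite{TL} developed a randomized block primal-dual method for problems with many blocks and few constraints. They proved last-iterate rates $\Oc(n/k)$ and $\Oc(n^2/k^2)$ after $k$ block updates, and they justified optimality through the case $n=1$. This leaves open the right dependence on $n$ when $n\gg d$.

To be concrete, let $\norm{K_i}\le\beta$, let each domain have diameter at most $r$, and put $L:=n\beta r$. Let $R_y$ bound the norm of a Lagrange multiplier. The initial primal distance can be as large as $\sqrt n\,r$, so the leading term of the $\Oc(n/k)$ bound is $\sqrt n\,LR_y/k$. The factor $\sqrt n$ is necessary if $d$ is large enough \cite{WS}. We ask whether it can be removed for small $d$ \emph{without making the iterations more expensive}.

\medskip\noindent\textbf{Related work.}
We normalize $L=R_y=1$. For nonsmooth problems with a proximal oracle, $\Ot(n+\sqrt n/\eps)$ is the best bound we know of for accelerated dual coordinate methods \cite{LLX,SZ}, accelerated variance reduction \cite{AZ}, and randomized primal-dual methods \cite{ACW,CERS,SWD,TL,ZX}. Its strongly convex counterpart is $\Ot(n+\sqrt{n/(\mu\eps)})$. Woodworth and Srebro \cite{WS} proved matching lower bounds in high dimension. The stochastic subgradient method needs $\Oc(1/\eps^2)$ calls.

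Methods that exploit a small dimension typically use matrix computations. Cutting-plane methods make $\Ot(nd)$ block calls and maintain a $d\times d$ matrix \cite{LSW}; see \cite{DJLPY,FG} for structured variants. For explicit data there are fast interior-point methods for tall linear programs \cite{BLSS}, and leverage score sampling replaces $\sqrt n$ by $\sqrt d$ in accelerated least squares \cite{AKKLNS}.

Our algorithm borrows from several sources. It uses the anchor of SVRG \cite{JZ}, heavy-ball dynamics \cite{Po}, and a Poisson clock as in \cite{Ev}. Exponential step lengths appear in nonsmooth nonconvex optimization in \cite{ZC}. The closest relatives come from sampling. The bouncy particle and zig-zag processes preserve a Gibbs law even with subsampled gradients and control variates \cite{BFR,BVD}. Monmarch\'e, Rousset, and Zitt \cite{MRZ} construct velocity jumps that preserve this law and approximate Hamiltonian motion. We use a different jump rule in the same spirit, and our analysis needs no mixing estimate. Our primal recovery step is the recursive regularization of Carmon, Jambulapati, O'Carroll, and Sidford \cite{CJOS}.

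\medskip\noindent\textbf{Contribution.}
We prove three results.
\begin{itemize}
\item[(a)] We solve \eqref{P} and its dual with $\Ot(n+\sqrt d\,LR_y/\eps)$ block updates of first-order cost (Theorem~\ref{th:general}). The guarantee covers the primal objective, primal feasibility, and the dual objective. Apart from polylogarithmically many passes over the blocks, the rate is $\Ot(\sqrt d\,LR_y/k)$.
\item[(b)] For \eqref{Pmu} and its dual, the rate is $\Ot(dL^2/(\mu k^2))$ (Theorem~\ref{th:strong}).
\item[(c)] For $d\le n$, the accuracy that we reach with $\Ot(n)$ updates is optimal among all randomized algorithms, up to logarithmic factors (Theorem~\ref{th:lower}).
\end{itemize}

\noindent\textbf{Comparison.}
Our accuracy-dependent terms are smaller than those of the accelerated methods above by the factor $\sqrt{n/d}$, up to logarithms. For example, at normalized accuracy $\eps=\sqrt d/n$, their bound is $\Ot(n^{3/2}/\sqrt d)$, the cutting-plane bound is $\Ot(nd)$, and ours is $\Ot(n)$. Our dual guarantees need only subgradients. Our primal output is a value of the proximal operator, whereas the last iterate in \cite{TL} is a convex combination of earlier proximal points and the starting point.

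The results have limits. We gain nothing when $d\ge n$. We need bounded domains throughout, while \cite{TL} needs this only for its dual bound. We do not cover the nonseparable smooth term allowed in \cite{TL}. Finally, after $T$ passes our upper and lower bounds differ by a factor $\Ot(T)$.

\medskip\noindent\textbf{Content.}
Section~\ref{sec:background} gives the assumptions. Section~\ref{sec:algorithm} presents the algorithm and its guarantees, and Section~\ref{sec:lower} states the lower bound. The theorems are proved in Section~\ref{sec:proofs}.

\section{Assumptions and Background}\label{sec:background}

\subsection{Notation and cost model}
All norms are Euclidean or spectral, and $\log$ is the natural logarithm. We write $\nnz(K_i)$ for the number of nonzero entries of $K_i$. The symbol $\Ot$ hides factors that are polylogarithmic in the problem parameters. We use exact real arithmetic. Evaluating an elementary function and drawing a uniform, Gaussian, or exponential scalar each have unit cost.

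\subsection{Assumptions and a dual gap function}
\begin{assumption}\label{as:A}
Each $f_i$ is proper, closed, and convex, with bounded domain. We know numbers $L_i>0$ such that $\norm{K_i(x_i-x_i')}\le L_i$ for all $x_i,x_i'\in\dom f_i$. We put $L:=\sum_iL_i$.
\end{assumption}

A \emph{block call} at $y$ returns a best response
\[
x_i(y)\in\argmin_{x_i}\{f_i(x_i)+\ip{y,K_ix_i}\},\qquad\text{and hence}\qquad s_i(y):=-K_ix_i(y)\in\partial\phi_i(y).
\]
We take $s_i$ to be a fixed Borel map. Each $\phi_i$ is finite and convex on $\R^d$, and its subgradients lie in $-K_i\dom f_i$. Therefore
\begin{equation}\label{eq:spread}
\norm{s-s'}\le L_i\qquad\text{for all }y,y'\in\R^d,\ s\in\partial\phi_i(y),\ s'\in\partial\phi_i(y').
\end{equation}
Our dual results hold for any finite convex functions $\phi_i$ that satisfy \eqref{eq:spread}.

For $\mu>0$, let $y_\mu$ be the minimizer of $\Psi_\mu$, and put $\Psi_\mu'(y):=\sum_is_i(y)+b+\mu y$. We measure progress by
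\begin{equation}\label{eq:gap}
\Gc(y):=\ip{\Psi_\mu'(y),\,y-y_\mu}\ \ge\ \Psi_\mu(y)-\Psi_\mu^\star .
\end{equation}

\section{Randomized Block Primal-Dual Algorithm with Thinned Momentum Steps}\label{sec:algorithm}

\subsection{The idea and the complete algorithm}
\noindent\textbf{Main idea.}
Given an anchor $\bar y$, we split off the linearization errors
\begin{equation}\label{eq:B}
B_i(y):=\phi_i(y)-\phi_i(\bar y)-\ip{s_i(\bar y),y-\bar y}\ge0,\qquad B:=\sum_iB_i .
\end{equation}
The rest, $Q:=\Psi_\mu-B$, is a known quadratic. We move $y$ with velocity $v$ along the heavy-ball flow of $Q$. At random times, a sampled subgradient $g$ of some $B_i$ changes the velocity.

In a standard stochastic momentum method, the noise of these steps accumulates. We therefore accept a step with a probability that is slightly larger when $\ip{g,v}>0$ and slightly smaller when $\ip{g,v}<0$. This removes kinetic energy along the direction in which noise is added. With exponential step lengths, the two effects cancel almost exactly. The total effect of the noise is then governed by an entropy in dimension $2d$.

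The acceptance rule biases the mean force of each block. Our constants keep this force between $1$ and $3/2$ times the true one. Since $B_i\ge0$, the bias costs at most $B(y_\mu)/2$, and this term contracts when the anchor is updated.

\medskip\noindent\textbf{The complete algorithm.}
Algorithm~\ref{alg:dual} solves \eqref{D}. It uses the parameters and the soft clipping function
\begin{equation}\label{eq:theta}
N_j:=e^3\,2^{j/4}\quad(j\ge0),\qquad\qquad \theta_N(u):=\log\frac{Ne^u+1}{N+e^u}.
\end{equation}
The function $\theta_N$ is odd, has the sign of $u$, and satisfies $|\theta_N|\le\log N$. Hence the probability in Step~\ref{st:kick} lies in $[2/5,3/5]$. All random draws are independent.

\begin{algorithm}[ht]
\caption{(Dual method with thinned momentum steps)}\label{alg:dual}
\begin{algorithmic}[1]
\State \textbf{Input:} $\mu>0$ and a tolerance $\eps>0$. Set $\bar y^0:=-(b+\sum_is_i(0))/\mu$.
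\State Let $j_{\max}$ be the first $j\ge0$ with $140\,dL^2\log N_j\le\mu\eps N_j^2$.
\For{$j=1,\dots,j_{\max}$}
\State Set $\bar y:=\bar y^{j-1}$, $N:=N_j$, $\ell:=\log N$, $\sigma:=L/(\mu N)$, and $\Lambda:=\frac{25}2N\ell$.
\State Compute $c:=-(b+\sum_is_i(\bar y))/\mu$ in one pass over the blocks.
\State Draw $y\sim\mathcal N(\bar y,\sigma^2N^{-2}I)$, $v\sim\mathcal N(0,\sigma^2I)$, and $\tau$ uniform on $[0,2]$.
\State Follow the flow $\dot y=v$, $\dot v=c-y-v$ on $[0,\tau]$, with the following interruptions.
\For{each arrival in $[0,\tau]$ of a Poisson process of rate $\Lambda$}
\State Sample $i$ with probability $L_i/L$, and set $g:=s_i(y)-s_i(\bar y)$.
\State\label{st:u} Set $\eta:=\norm g/(5\ell L_i)$ and $u:=\ip{g,v}/(\sigma\norm g)$, with $u:=0$ if $g=0$.
\State\label{st:kick} With probability $\frac12(1+\eta\,\theta_N(u))$, draw $\zeta\sim\mathrm{Exp}(1)$ and set $v:=v-\dfrac{\sigma\zeta}{5\ell L_i}\,g$.
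\EndFor
\State Set $\bar y^j:=y$, the position at time $\tau$.
\EndFor
\State \textbf{Output:} $\bar y^{j_{\max}}$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:primal} produces a primal point by the scheme of \cite{CJOS}. Here $R_x>0$ bounds the diameter of $\dom f$, and $\norm K$ may be replaced by any upper bound. Both enter the complexity only through logarithms.

\begin{algorithm}[ht]
\caption{(Primal-dual method)}\label{alg:primal}
\begin{algorithmic}[1]
\State \textbf{Input:} $\mu>0$, $\eps>0$, and $x^0\in\dom f$. Set $\rho_t:=2^t\eps/R_x^2$ for $t\ge0$.
\State Let $J$ be the first integer $J\ge1$ with $\mu\rho_{J-1}\ge\norm K^2$.
\For{$t=1,\dots,J$}
\State Set $f^t:=f+\sum_{r<t}\frac{\rho_r}2\norm{\cdot-x^r}^2$.
\State Run Algorithm~\ref{alg:dual} with $f^t$ in place of $f$ and tolerance $\eps/(4J)$. Call its output $y^t$.
\State Set $x^t:=\argmin_x\{f^t(x)+\ip{y^t,Kx}\}$.
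\EndFor
\State \textbf{Output:} $x^J$.
\end{algorithmic}
\end{algorithm}

\medskip\noindent\textbf{Per-iteration complexity.}
We call one outer step of Algorithm~\ref{alg:dual} an \emph{epoch}, and one Poisson arrival an \emph{inner iteration}. The flow has a closed form, so an inner iteration costs one block call and $\Oc(d)$ further operations. If $s_i(\bar y)$ is recomputed by a second call instead of being stored, the working memory is $\Oc(d)$ numbers, apart from the sampling weights. In Algorithm~\ref{alg:primal}, $f^t$ is separable and has the same domain as $f$. A block call for $f^t$ is one evaluation of a proximal operator of $f_i$.

\subsection{Guarantees in the general convex case}
\begin{theorem}\label{th:general}
Let $\eps,R_y>0$, and put $\mu:=\eps/R_y^2$ and $\chi:=2+\sqrt d\,LR_y/\eps$.
\begin{itemize}
\item[(a)] Suppose that \eqref{eq:spread} holds and that $\Psi_0$ has a minimizer of norm at most $R_y$. Then the output $y$ of Algorithm~\ref{alg:dual} with tolerance $\eps/2$ satisfies $\E[\Psi_0(y)-\Psi_0^\star]\le\eps$. The expected number of block calls is
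\[
\Oc\big(n\log\chi+\chi\log^{3/2}\chi\big).
\]
\item[(b)] Suppose that Assumption~\ref{as:A} holds, that \eqref{P} is feasible, and that it has a Lagrange multiplier of norm at most $R_y$. Then the output of Algorithm~\ref{alg:primal} satisfies
\[
\big|\E f(x^J)-f^\star\big|\le3\eps\qquad\text{and}\qquad\big(\E\norm{Kx^J-b}^2\big)^{1/2}\le\frac{3\eps}{R_y}.
\]
The expected number of block proximal evaluations is $\Ot(n+\sqrt d\,LR_y/\eps)$.
\end{itemize}
\end{theorem}

\subsection{Guarantees in the strongly convex dual case}
\begin{theorem}\label{th:strong}
Let $\mu,\eps>0$, and put $\kappa:=2+dL^2/(\mu\eps)$.
\begin{itemize}
\item[(a)] Suppose that \eqref{eq:spread} holds. For every $j\le j_{\max}$, Algorithm~\ref{alg:dual} satisfies
\begin{equation}\label{eq:rate}
\E\big[\Psi_\mu(\bar y^j)-\Psi_\mu^\star\big]\le\E\,\Gc(\bar y^j)\le\frac{140\,dL^2\log N_j}{\mu N_j^2}.
\end{equation}
Computing $\bar y^j$ takes $j+1$ passes and, in expectation, at most $80N_j\log N_j$ inner iterations. In particular, the output has $\E\,\Gc\le\eps$, and the expected number of block calls is $\Oc(n\log\kappa+\sqrt\kappa\log^{3/2}\kappa)$.
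\item[(b)] Under Assumption~\ref{as:A}, Algorithm~\ref{alg:primal} satisfies $\E[F_\mu(x^J)-F_\mu^\star]\le\eps$. The expected number of block proximal evaluations is $\Ot(n+\sqrt\kappa)$.
\end{itemize}
\end{theorem}

\subsection{Two special cases}
\noindent\textbf{Nonsmooth finite sums.}
The first case needs no proximal oracle for the summands.

\begin{corollary}\label{cor:sum}
Let $\varphi:=\frac1n\sum_i\varphi_i$, where each $\varphi_i$ is convex and $M$-Lipschitz on $\R^d$. Let $Y$ be closed and convex, and suppose that $\varphi$ has a minimizer over $Y$ of norm at most $R$. Then one can find $y\in Y$ with $\E\varphi(y)-\min_Y\varphi\le\eps$ in $\Ot(n+\sqrt d\,MR/\eps)$ expected steps, using $\Oc(d)$ memory. A step consists of $\Oc(1)$ component subgradients or projections onto $Y$, and $\Oc(d)$ operations.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:general}(a) with $b=0$ to the functions $\varphi_i/n$ and $M\,\mathrm{dist}(\cdot,Y)$, so that $L=4M$. Then project the output onto $Y$. The inequality $\varphi(\mathrm{proj}_Yy)\le\varphi(y)+M\,\mathrm{dist}(y,Y)$ shows that the penalty is exact and that the projection preserves the guarantee.
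\end{proof}

\noindent\textbf{Support vector machines.}
Let $\phi_i(y)=\frac1n\max\{0,1-\ip{a_i,y}\}$ with $\norm{a_i}\le1$, and let $b=0$. Then $L=1$, and Theorem~\ref{th:strong} gives $\Ot(n+\sqrt{d/(\mu\eps)})$ row accesses. The accelerated bound in \cite{SZ} is $\Ot(n+\sqrt{n/(\mu\eps)})$.

\subsection{Sparse implementation}
Between two velocity changes, each coordinate pair of $(y-c,v)$ evolves by the same $2\times2$ matrix
\[
A(t):=\exp\left(t\begin{pmatrix}0&1\\-1&-1\end{pmatrix}\right).
\]
We store these pairs multiplied by $A(-t)$, so the stored values do not change along the flow. Since $t\le2$, both $A(t)$ and $A(-t)$ are bounded. An inner iteration reads and writes only the coordinates that correspond to nonzero rows of $K_i$. We also store the anchor responses $x_i(\bar y)$ and sample $i$ from an alias table. An inner iteration then costs one block call and $\Oc(p_i+\nnz(K_i))$ operations. Full vectors in $\R^d$ are handled only at the start and the end of an epoch.

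\section{A Lower Bound}\label{sec:lower}

For $M=R=1$, Corollary~\ref{cor:sum} reaches accuracy $\sqrt d/n$ with $\Ot(n)$ calls. The next theorem shows that this accuracy is the best possible up to logarithmic factors, even with unlimited memory and computation. A query selects one component. It asks either for the value and least-norm subgradient at any point, or for a proximal point with any step size.

\begin{theorem}\label{th:lower}
There is an absolute constant $c_0>0$ with the following property. Let $T\ge1$ and $n\ge2$ be integers, and let $c_0^{-1}T^3\log n\le d\le n$. For every randomized algorithm that makes at most $nT$ queries, there are convex $2$-Lipschitz functions $\varphi_1,\dots,\varphi_n$ on $\R^d$ such that their average $\varphi$ has a minimizer in the unit ball and the output $\hat y$ satisfies
\[
\E\,\varphi(\hat y)-\min\varphi\ \ge\ \frac{c_0\sqrt d}{n\,T^2\sqrt{\log n}}.
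\]
\end{theorem}

These instances have the form \eqref{D} with $f_i=(\varphi_i/n)^*$, $K_i=-I$, and $b=0$. By Moreau's identity, the bound also covers proximal calls to the $f_i$.

\section{Proofs of the Main Results}\label{sec:proofs}

Subsections~\ref{ss:scalar}--\ref{ss:key} analyze one epoch of Algorithm~\ref{alg:dual}. We fix the anchor $\bar y$ and $N\ge e^3$, and write $\ell=\log N\ge3$ and $\theta=\theta_N$.

\subsection{Preliminary results}\label{ss:scalar}
Define
\[
U(u):=\int_0^u\theta(t)\,dt\qquad\text{and}\qquad W(u):=\frac{u^2}2-U(u).
\]
The first part of the next lemma says that the acceptance rule is exactly balanced for the energy $U$. The second part bounds the cost of using the true kinetic energy $u^2/2$ instead.

\begin{lemma}\label{le:scalar}
Let $u\in\R$, $0\le\eta\le1/(5\ell)$, and $\zeta\sim\mathrm{Exp}(1)$. Then
\begin{align}
&\int_0^\infty\big(1+\eta\,\theta(u+\eta t)\big)\,e^{U(u)-U(u+\eta t)-t}\,dt=1,\label{eq:balance}\\
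&\big(1+\eta\,\theta(u)\big)\,\E\big[W(u-\eta\zeta)-W(u)\big]+\eta W'(u)\le\frac{7\eta^2}N.\label{eq:defect}
\end{align}
\end{lemma}

\begin{proof}
The integrand in \eqref{eq:balance} is the derivative of $-e^{U(u)-U(u+\eta t)-t}$. This function equals $-1$ at $t=0$, and it tends to $0$ because $|\eta\theta|\le1/5$.

For \eqref{eq:defect}, put $a_\pm:=e^{\pm u}/N$. By \eqref{eq:theta},
\[
W'(u)=\log(1+a_+)-\log(1+a_-),\qquad W''(u)=\frac{a_+}{1+a_+}+\frac{a_-}{1+a_-}.
\]
In particular, $W''(u-t)\le e^tW''(u)$ for $t\ge0$. Two integrations by parts give
\[
\E\big[W(u-\eta\zeta)-W(u)\big]=-\eta W'(u)+\eta^2\,\E W''(u-\eta\zeta)\le-\eta W'(u)+\frac{\eta^2}{1-\eta}W''(u).
\]
Since $(1+\eta\theta)/(1-\eta)\le3/2$, the left side of \eqref{eq:defect} is at most $\eta^2(\frac32W''-\theta W')(u)$. This expression is even in $u$, so we may assume $u\ge0$. Then $W'\ge0$, and
\[
W''\le\log(1+a_+)+\log(1+a_-)\le W'+\frac2N.
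\]
Hence $\frac32W''-\theta W'\le(\frac32-\theta)W'+3/N$. This suffices if $\theta\ge3/2$.

If $\theta<3/2$, then \eqref{eq:theta} gives $a_+/(1+a_+)\le e^\theta/N\le1/2$. Therefore
\[
W'\le-\log\Big(1-\frac{a_+}{1+a_+}\Big)\le\frac{2e^\theta}N.
\]
Since $(\frac32-\theta)e^\theta\le e^{1/2}<2$, we obtain $(\frac32-\theta)W'\le4/N$.
\end{proof}

\subsection{A change of measure}\label{ss:measure}
Let $X_t=(y_t,v_t)$, $0\le t\le2$, be the state of the epoch, continued beyond $\tau$ if necessary. It is independent of $\tau$. Write $g_i(y):=s_i(y)-s_i(\bar y)$. Let $\eta_i=\eta_i(y)$ and $u_i=u_i(y,v)$ be the quantities of Step~\ref{st:u} for block $i$. By \eqref{eq:spread}, $\eta_i\le1/(5\ell)$.

Put $\lambda_i:=\Lambda L_i/(2L)$. Accepted steps of block $i$, which we call \emph{jumps}, occur at rate $\lambda_i(1+\eta_i\theta(u_i))$. A jump keeps $y$ fixed, translates $v$ along $g_i$, and changes $u_i$ to $u_i-\eta_i\zeta$. Define
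\begin{equation}\label{eq:S}
S_t:=-d\cdot t+\int_0^t\sum_i\lambda_i\eta_i\,\theta(u_i)\,ds+\sum_{\text{jumps in }[0,t]}\big[U(u_i-\eta_i\zeta)-U(u_i)\big].
\end{equation}
In the last sum, $i$ and $\zeta$ belong to the jump, and $u_i$ is evaluated just before it. The jump rates are bounded, the flow is affine, and $U$ is Lipschitz. So $X_t$ and $S_t$ have moments of all orders, uniformly on $[0,2]$.

The next identity is of the type known from nonequilibrium statistical mechanics \cite{Cr,Ja}. It needs no continuity of the subgradients.

\begin{lemma}\label{le:measure}
Let $\E_\xi$ denote expectation for the process started at $X_0=\xi$. For every $t\in[0,2]$ and every Borel function $\psi\ge0$ on $\R^{2d}$,
\[
\int_{\R^{2d}}\E_\xi\big[e^{S_t}\psi(X_t)\big]\,d\xi=\int_{\R^{2d}}\psi .
\]
\end{lemma}

\begin{proof}
Given $\xi$, a path with $k$ jumps is described by times $t_1<\dots<t_k$ and marks $(i_l,\zeta_l)$. Its probability density is
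\[
\exp\Big(-\int_0^t\sum_i\lambda_i\big(1+\eta_i\theta(u_i)\big)\,ds\Big)\prod_{l=1}^k\lambda_{i_l}\big(1+\eta_{i_l}\theta(u_{i_l})\big)e^{-\zeta_l},
\]
where the $l$-th factor is evaluated just before $t_l$. Since $\sum_i\lambda_i=\Lambda/2$, multiplication by $e^{S_t}$ turns this density into
\begin{equation}\label{eq:tilted}
e^{-d\cdot t}\,e^{-\Lambda t/2}\prod_{l=1}^k\lambda_{i_l}\,\beta_{i_l}(X_{t_l},\zeta_l).
\end{equation}
Here $X_{t_l}$ is the state just \emph{after} the jump, and
\[
\beta_i(X,\zeta):=\big(1+\eta_i\theta(u_i+\eta_i\zeta)\big)\,e^{U(u_i)-U(u_i+\eta_i\zeta)-\zeta},
\]
with $\eta_i$ and $u_i$ evaluated at $X$. By \eqref{eq:balance}, $\int_0^\infty\beta_i(X,\zeta)\,d\zeta=1$ for every $X$.

Fix the times and the marks. Each jump translates $v$ by a Borel function of $y$. It is thus a Borel bijection, and it preserves Lebesgue measure by Fubini's theorem. The flow has divergence $-d$. Hence $\xi\mapsto\xi':=X_t$ is a bijection that multiplies volumes by $e^{-d\cdot t}$. We change variables from $\xi$ to $\xi'$, which removes the first factor in \eqref{eq:tilted}.

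Now $X_{t_l}$ is determined by $\xi'$, the times, and the marks with index larger than $l$. We can therefore integrate out $(i_1,\zeta_1)$, then $(i_2,\zeta_2)$, and so on. Each step gives the factor $\Lambda/2$, and the times give $t^k/k!$. By Tonelli's theorem, the left side of the claim equals
\[
\int\psi(\xi')\,d\xi'\ \sum_{k\ge0}e^{-\Lambda t/2}\frac{(\Lambda t/2)^k}{k!}=\int\psi .\qedhere
\]
\end{proof}

\subsection{Lyapunov function and key estimate}\label{ss:key}
\begin{lemma}\label{le:epoch}
The output $y_\tau$ of an epoch with anchor $\bar y$ satisfies
\[
\E\,\Gc(y_\tau)\le\frac12\,\Gc(\bar y)+\frac{4\,dL^2\log N}{3\mu N^2}.
\]
\end{lemma}

\begin{proof}
Dividing $\phi_i$, $b$, $L_i$, and $\mu$ by $\mu$ leaves the epoch unchanged and divides both sides by $\mu$. So we assume $\mu=1$ and write $\Psi=\Psi_1$. Then $\sigma=L/N$, and
\begin{equation}\label{eq:force}
\lambda_i\cdot\frac{\sigma}{5\ell L_i}=\frac54 .
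\end{equation}
With $B_i$ as in \eqref{eq:B} and $Q=\Psi-B$, we have $g_i(y)\in\partial B_i(y)$, $\nabla Q(y)=y-c$, and $\Psi'=\nabla Q+\sum_ig_i$. Put $z:=y-y_\mu$ and $B^\star:=B(y_\mu)$. Expanding $Q(y_\mu)=\Psi^\star-B^\star$ around $\bar y$ gives
\begin{equation}\label{eq:anchor}
\Gc(\bar y)=\Psi(\bar y)-\Psi^\star+\tfrac12\norm{\bar y-y_\mu}^2+B^\star .
\end{equation}
Our Lyapunov function is $\mathcal E_t:=V(X_t)-\sigma^2S_t$, where
\[
V(y,v):=\tfrac12\norm{v+z}^2+Q(y)+\tfrac54B(y)-\Psi^\star\ \ge\ \tfrac12\norm{v+z}^2+\tfrac12\norm z^2 .
\]
The inequality follows from $B\ge0$ and the strong convexity of $\Psi$.

\smallskip\noindent\emph{Step 1: The drift.}
Between jumps, $t\mapsto B_i(y_t)$ is Lipschitz. Wherever it is differentiable, its derivative is $\ip{g_i(y_t),v_t}$, because $s\mapsto B_i(y_s)-\ip{g_i(y_t),y_s}$ is minimized at $s=t$. Along the flow we also have $\frac{d}{dt}(v+z)=-\nabla Q$. By \eqref{eq:force}, $\frac54\ip{g_i,v}=\sigma^2\lambda_i\eta_iu_i$. Hence, for almost every $t$,
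\[
\frac{d}{dt}V=-\ip{\nabla Q,z}+\sigma^2\sum_i\lambda_i\eta_iu_i .
\]
Using \eqref{eq:S} and $W'(u)=u-\theta(u)$, we get
\begin{equation}\label{eq:flow}
\frac{d}{dt}\mathcal E_t=-\ip{\nabla Q,z}+\sigma^2d+\sigma^2\sum_i\lambda_i\eta_iW'(u_i).
\end{equation}
A jump of block $i$ changes $\frac12\norm v^2$ by $\frac{\sigma^2}2[(u_i-\eta_i\zeta)^2-u_i^2]$. It therefore changes $\mathcal E_t$ by
\begin{equation}\label{eq:jump}
\sigma^2\big[W(u_i-\eta_i\zeta)-W(u_i)\big]-\frac{\sigma\zeta}{5\ell L_i}\ip{g_i,z}.
\end{equation}
By the compensation formula, the expected sum of these changes is the expected time integral of their means times their rates. Put
\[
w_i:=\tfrac54\big(1+\eta_i\theta(u_i)\big)\in\big[1,\tfrac32\big].
\]
Combining \eqref{eq:flow} and \eqref{eq:jump} with \eqref{eq:force} and \eqref{eq:defect}, we obtain
\[
\E[\mathcal E_2-\mathcal E_0]\le\E\int_0^2\Big(-\Big\langle\nabla Q+\sum_iw_ig_i,\,z\Big\rangle+\sigma^2d+\frac{7\sigma^2}N\sum_i\lambda_i\eta_i^2\Big)dt .
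\]
The last term is at most $\frac{7\sigma^2}N\cdot\frac\Lambda2\cdot\frac1{25\ell^2}=\frac{7\sigma^2}{4\ell}\le\sigma^2d$. By convexity, $\ip{g_i,z}\ge B_i(y)-B_i(y_\mu)\ge-B_i(y_\mu)$. Thus
\[
\Big\langle\nabla Q+\sum_iw_ig_i,\,z\Big\rangle=\Gc(y)+\sum_i(w_i-1)\ip{g_i,z}\ge\Gc(y)-\tfrac12B^\star .
\]
Since $\tau$ is uniform on $[0,2]$ and independent of the process, it follows that
\begin{equation}\label{eq:drift}
2\,\E\,\Gc(y_\tau)\le\E\mathcal E_0-\E\mathcal E_2+B^\star+4\sigma^2d .
\end{equation}

\noindent\emph{Step 2: The final value.}
Let $p_0$ be the Gaussian density of $X_0$, so that $\E\log p_0(X_0)=-d\log(2\pi e\sigma^2/N)$. Consider the probability density
\[
\psi(y,v):=(2\pi\sigma^2)^{-d}\exp\Big(-\frac{\norm{v+z}^2+\norm z^2}{2\sigma^2}\Big).
\]
Lemma~\ref{le:measure} gives $\E[e^{S_2}\psi(X_2)/p_0(X_0)]=1$. By Jensen's inequality and the lower bound on $V$,
\[
\sigma^2\,\E S_2\le\sigma^2\,\E\big[\log p_0(X_0)-\log\psi(X_2)\big]\le\E V(X_2)+\sigma^2d\,(\ell-1).
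\]
That is, $-\E\mathcal E_2\le\sigma^2d\,(\ell-1)$.

\smallskip\noindent\emph{Step 3: The initial value.}
We have $B_i(y)\le\ip{g_i(y),y-\bar y}\le L_i\norm{y-\bar y}$. Hence $\E B(y_0)\le L\sigma\sqrt d/N=\sigma^2\sqrt d$. Using $S_0=0$, $Q(\bar y)=\Psi(\bar y)$, and \eqref{eq:anchor},
\[
\E\mathcal E_0\le\tfrac12\norm{\bar y-y_\mu}^2+\Psi(\bar y)-\Psi^\star+\sigma^2d\big(\tfrac12+N^{-2}+\tfrac54\big)\le\Gc(\bar y)-B^\star+2\sigma^2d .
\]

Inserting Steps 2 and 3 into \eqref{eq:drift} gives $2\,\E\,\Gc(y_\tau)\le\Gc(\bar y)+(\ell+5)\sigma^2d$. The claim follows from $\ell+5\le8\ell/3$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:strong}: The strongly convex dual case}
(a) There are $s_i^\star\in\partial\phi_i(y_\mu)$ with $\mu y_\mu=-b-\sum_is_i^\star$. By \eqref{eq:spread}, $\norm{\bar y^0-y_\mu}\le L/\mu$ and $\norm{\Psi_\mu'(\bar y^0)}\le L$. So $\Gc(\bar y^0)\le L^2/\mu$.

Put $\eps_j:=dL^2\log N_j/(\mu N_j^2)$. For $l\le j$ we have $\eps_l\le2^{(j-l)/2}\eps_j$. Also, $2^{-j}\le e^6/N_j^2$ and $\log N_j\ge3$, so $2^{-j}L^2/\mu\le135\,\eps_j$. Lemma~\ref{le:epoch} now yields
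\[
\E\,\Gc(\bar y^j)\le2^{-j}\frac{L^2}\mu+\frac43\sum_{l=1}^j2^{l-j}\eps_l\le\Big(135+\frac{4/3}{1-2^{-1/2}}\Big)\eps_j\le140\,\eps_j .
\]
Together with \eqref{eq:gap}, this proves \eqref{eq:rate}. Since $\E\tau=1$, the expected number of inner iterations is
\[
\sum_{l=1}^j\frac{25}2N_l\log N_l\le\frac{25/2}{1-2^{-1/4}}\,N_j\log N_j\le80N_j\log N_j .
\]
Finally, $N_{j_{\max}}=\Oc(\sqrt{\kappa\log\kappa})$ and $j_{\max}=\Oc(\log\kappa)$.

\smallskip
(b) We adapt the argument of \cite{CJOS}. Let $F^t:=f^t+\frac1{2\mu}\norm{K\cdot-\,b}^2$, with minimizer $x_\star^t$ and minimum $F_\star^t$. Put $y_\star^t:=(Kx_\star^t-b)/\mu$. By first-order optimality, $x_\star^t$ minimizes $\mathcal L^t:=f^t+\ip{y_\star^t,K\cdot}$. Hence $y_\star^t$ solves the dual problem of stage $t$. The gap \eqref{eq:gap} of that problem at $y^t$ is
\[
\Gc_t=\mu\norm{y^t-y_\star^t}^2-\ip{K(x^t-x_\star^t),\,y^t-y_\star^t}.
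\]
Part (a), applied conditionally on the earlier stages, gives $\E\,\Gc_t\le\eps/(4J)$.

The point $x^t$ minimizes $f^t+\ip{y^t,K\cdot}$, and $\mathcal L^t$ is $\rho_{t-1}$-strongly convex. Therefore
\begin{equation}\label{eq:primal}
\frac{\rho_{t-1}}2\norm{x^t-x_\star^t}^2\le\mathcal L^t(x^t)-\mathcal L^t(x_\star^t)\le-\ip{K(x^t-x_\star^t),\,y^t-y_\star^t}\le\Gc_t .
\end{equation}
We have $F_\star^1\le F_\mu^\star+\rho_0R_x^2/2=F_\mu^\star+\eps/2$. For $t<J$, \eqref{eq:primal} gives
\[
F_\star^{t+1}\le F_\star^t+\frac{\rho_t}2\norm{x_\star^t-x^t}^2\le F_\star^t+2\Gc_t .
\]
In the last stage, \eqref{eq:primal} and $\norm K^2\le\mu\rho_{J-1}$ give
\[
F^J(x^J)-F_\star^J=\mathcal L^J(x^J)-\mathcal L^J(x_\star^J)+\frac1{2\mu}\norm{K(x^J-x_\star^J)}^2\le2\Gc_J .
\]
Since $F_\mu\le F^J$, we conclude that $\E[F_\mu(x^J)-F_\mu^\star]\le\eps/2+2\sum_t\E\,\Gc_t\le\eps$. The cost is that of $J$ runs of Algorithm~\ref{alg:dual} and $J$ further passes, and $J$ is logarithmic. \hfill$\square$

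\subsection{Proof of Theorem~\ref{th:general}: The general convex case}
(a) We have $\Psi_0\le\Psi_\mu$ and $\Psi_\mu^\star\le\Psi_0^\star+\mu R_y^2/2=\Psi_0^\star+\eps/2$. The claim follows from Theorem~\ref{th:strong}(a), in which $\kappa=\Oc(\chi^2)$.

(b) Put $\nu:=(R_y/\eps)\,(\E\norm{Kx^J-b}^2)^{1/2}$. Since $F_\mu^\star\le f^\star$, Theorem~\ref{th:strong}(b) gives
\[
\E f(x^J)-f^\star+\eps\nu^2/2\le\eps .
\]
The multiplier gives $f(x)-f^\star\ge-R_y\norm{Kx-b}$ for all $x$, and so $\E f(x^J)-f^\star\ge-\eps\nu$. Hence $\nu^2\le2+2\nu$, which implies $\nu\le3$. Both estimates follow, and the cost is given by Theorem~\ref{th:strong}(b). \hfill$\square$

\subsection{Proof of Theorem~\ref{th:lower}: The lower bound}
We use randomly rotated chains as in \cite{WS}, and we hide their links in random components as in \cite{CJJS}.

\smallskip\noindent\emph{The instance.}
Put
\[
H:=16T,\qquad m:=\Big\lfloor\frac d{20480\,H^3\log n}\Big\rfloor,\qquad\gamma:=\frac1{\sqrt{mH}},\qquad\delta:=\frac\gamma{4H}.
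\]
For small enough $c_0$ we have $m\ge1$ and $n\ge12$. Let $e_{r,j}$, for $1\le r\le m$ and $1\le j\le H$, be a uniformly random orthonormal system. Define $z_{r,0}(y):=\gamma$ and $z_{r,j}(y):=\ip{e_{r,j},y}$. The $j$-th \emph{link} of chain $r$ is the affine function
\[
q_{r,j}:=z_{r,j-1}-z_{r,j}-\delta .
\]
Assign it to a component $\pi(r,j)$, chosen independently and uniformly from $\{1,\dots,n\}$. Let $\varphi_i$ be the maximum of $w(y):=2\max\{\norm y-1,0\}$ and the links assigned to $i$. Each $\varphi_i$ is nonnegative, convex, and $2$-Lipschitz. All of them vanish at the unit vector $\gamma\sum_{r,j}e_{r,j}$.

\smallskip\noindent\emph{An auxiliary run.}
We run the algorithm against an oracle that reveals the links of each chain in order. At a query to component $i$, and for each $r$, the oracle reveals the next link of chain $r$ for as long as that link is assigned to $i$. Revealing $q_{r,j}$ reveals $e_{r,j}$. The oracle then answers for the maximum of $w$ and the revealed links of $i$.

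The \emph{test point} of a query is the query point, or the returned point if the query is proximal. The output is also a test point. Condition on $\pi$ and on the randomness of the algorithm. Each test point, and each decision to reveal a vector, is then a function of the vectors revealed so far. By induction, every unrevealed vector is conditionally uniform on the unit sphere of their orthogonal complement. This complement has dimension at least $d/2$.

Call the run \emph{good} if every test point $y$ with $\norm y\le4$ satisfies $|z_{r,j}(y)|<\delta/2$ for all vectors $e_{r,j}$ that are still unrevealed. By the spherical cap bound and a union bound, the run fails to be good with probability at most
\[
(nT+1)\,mH\cdot2e^{-d\delta^2/256}\le2n^3\cdot n^{-5}\le\tfrac14 .
\]

Consider a query to $i$ in a good run, with test point $y$, and let $q_{r,j}$ be an unrevealed link of $i$. It is not the next link of its chain, so $j\ge2$ and both $e_{r,j-1}$ and $e_{r,j}$ are unrevealed. If $\norm y\le4$, then $q_{r,j}(y)<0\le w(y)$. If $\norm y>4$, then $q_{r,j}(y)\le\sqrt2\norm y<w(y)$. Thus the auxiliary function equals $\varphi_i$ near $y$, and the answer is the true one. A good run therefore coincides with the true run.

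\smallskip\noindent\emph{Many chains stay incomplete.}
Call a link \emph{fast} if it is revealed at most $n/4$ queries after the previous link of its chain, or after the start if it is the first link. Fix $(r,j)$, and consider the modified run in which this link is never revealed. That run is independent of $\pi(r,j)$. It makes the same queries as the auxiliary run up to and including the query that reveals the link. So the link is fast with probability at most $(n/4+1)/n\le1/3$.

A chain that is fully revealed within $nT$ queries has at least $H-4T=12T$ fast links. By Markov's inequality, this happens with probability at most $4/9$. The probability that some link of a given chain shares its component with any other link is at most $mH^2/n\le1/18$. Call a chain \emph{useful} if neither event occurs. For each $r$, the probability that the run is good and chain $r$ is useful is at least $1/4$.

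\smallskip\noindent\emph{The error.}
Suppose that the run is good and $\norm{\hat y}\le4$. For each useful chain,
\[
\sum_{j=1}^H\varphi_{\pi(r,j)}(\hat y)\ge\sum_{j=1}^Hq_{r,j}(\hat y)=\gamma-z_{r,H}(\hat y)-H\delta\ge\frac\gamma2 .
\]
The links of useful chains lie in distinct components. Hence $n\varphi(\hat y)$ is at least $\gamma/2$ times the number of useful chains. This also holds if $\norm{\hat y}>4$, since then $\varphi(\hat y)\ge6$. Consequently,
\[
\E\,\varphi(\hat y)\ge\frac{m\gamma}{8n}=\frac1{8n}\sqrt{\frac mH}\ge\frac{c_0\sqrt d}{nT^2\sqrt{\log n}}
\]
for small enough $c_0$. This expectation includes the random instance, so some fixed instance satisfies the same bound. \hfill$\square$

\section{Conclusions}
For separable convex problems with bounded blocks, the factor $\sqrt n$ in the complexity of randomized block primal-dual methods can be replaced by $\sqrt d$, up to logarithms. This requires neither a stronger oracle nor more expensive iterations. The resulting accuracy is nearly optimal for a polylogarithmic number of passes. We have not determined the best rate at this iteration cost when many more passes are allowed. Other questions that we leave open are the inclusion of a nonseparable smooth term and the behavior of the method in finite precision and in experiments.

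\end{document}
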